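\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsthm, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{theorem}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Qbar{\overline{\mathbb{Q}}}
\def\CC{\mathcal{C}}
\def\W{\mathcal{W}}
\def\F{\mathcal{F}}
\def\ty{\mathfrak{t}}
\def\RE{\operatorname{Re}}

\title{Galois conjugates of finite slope families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the infinite fern of Gouv\^ea and Mazur is connected over $\Q$. That is, for every odd prime $p$, any two irreducible components of the $p$-adic eigencurve of tame level one are joined by a chain in which each step is a Tate twist or a Galois conjugation of a classical eigenform. In arbitrary tame level, the same holds for components through eigenforms with matching local types. We first show that a Galois stable set of finite slope families obeys a trace formula of Eichler--Selberg shape. We then deduce a zero-one law from the Rankin--Selberg functional equation.
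\end{abstract}

\tableofcontents

\section*{Introduction and notations}

Crystalline and semi-stable periods continue analytically along a finite slope family of Galois representations. This was shown by Kisin \cite{Ki} for the eigencurve, and in much greater generality by Liu \cite{Liu} and by Kedlaya, Pottharst and Xiao \cite{KPX}. It allows one to carry information from some members of a family to the others. Skinner and Urban \cite{SU} use this principle to produce Selmer classes, and Newton and Thorne \cite{NT} use it to propagate symmetric power functoriality. Its reach depends on a global question, which goes back to Coleman and Mazur \cite{CM}: how are the different families related to one another?

No $p$-adic deformation can relate all of them. The residual representation is constant in a family, and already in tame level one the number of residual representations grows with $p$. However, the classical members of a family have algebraic Hecke eigenvalues, and $\mathrm{Gal}(\Qbar/\Q)$ can move them to other families. Maeda's conjecture \cite{HM} predicts that this action is transitive on the level one eigenforms of each weight. In this paper we prove a transitivity theorem for the families themselves.

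We now state the result. Fix an odd prime $p$, an integer $N\geq1$ prime to $p$, and an integer $r_0\geq1$. Let $\CC$ be the reduced eigencurve of tame level $\Gamma_1(N)$ over $\C_p$. By a \emph{family} we mean an irreducible component of $\CC$. A pair $(k,\psi)$ is \emph{admissible} if $k\geq2$ is an integer and $\psi$ is a finite order character of $\Z_p^\times$ of conductor greater than $p^{r_0}$. A point of $\CC$ of admissible weight is \emph{classical} if it comes from a classical cusp form or from an ordinary Eisenstein series.

\begin{defn}\label{def:link}
Two families $E$ and $E'$ are \emph{adjacent} if there are points $x\in E$, $x'\in E'$ and an admissible pair $(k,\psi)$ such that one of the following holds.
\begin{enumerate}
\item[(1)] The point $x$ is classical of weight $(k,\psi)$, and $x'=\sigma(x)$ for some $\sigma\in\mathrm{Gal}(\Qbar/\Q)$.
\item[(2)] The point $x'$ has weight $(2-k,\psi)$, and $x=\theta^{k-1}x'$, where $\theta$ multiplies the $n$-th Fourier coefficient by $n$.
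\end{enumerate}
Two families are \emph{linked} if they are joined by a finite chain of adjacent families.
\end{defn}

In case (2) the Galois representations of $x$ and $x'$ differ by a Tate twist. Thus $E$ and $E'$ already meet in the infinite fern \cite{GM}, which is the image of $\CC$ in the space of Galois representations up to twist. Only case (1) can change the projective residual representation.

\begin{defn}\label{def:type}
Let $q$ be a prime, and consider the irreducible tempered representations of $\mathrm{GL}_2(\Q_q)$ with a given central character. Two of them have the same \emph{type} if they are isomorphic, or if they are principal series whose inducing characters agree on $\Z_q^\times$ up to order. The type of a cuspidal eigenform at $q$ is that of its unitarily normalized local component.
\end{defn}

Our main result is the following. Note that it becomes stronger as $r_0$ increases.

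\begin{theorem}\label{thm:main}
For every sufficiently large $r_0$, the following are true.
\begin{enumerate}
\item[(1)] If $N=1$, then any two families are linked.
\item[(2)] Let $f$ and $g$ be cuspidal classical points of admissible weights $(k,\psi)$ and $(k',\psi)$, with $k\equiv k' \pmod{2(p-1)}$. Suppose that they have the same nebentypus, and the same type at every $q\mid N$. Then every family through $f$ is linked to every family through $g$.
\item[(3)] There are only finitely many classes of linked families.
\end{enumerate}
\end{theorem}

Some local condition is needed in (2), since the traces of inertia at $q\mid N$ are preserved along a chain up to Galois conjugation. Every family of tame level one contains eigenforms of level one, so passing to residual representations gives the following.

\begin{cor}
Consider the graph whose vertices are the semisimple mod $p$ Galois representations of level one eigenforms, up to cyclotomic twist. Join two vertices if they are the reductions of two Galois conjugate eigenforms of $p$-power level. This graph is connected for every odd prime $p$.
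\end{cor}

The earlier connectedness theorems that we know vary the prime. Mazur \cite[II.10]{Ma} proved that the spectrum of the Hecke algebra of weight two and prime level is connected. Dieulefait \cite{Di} joins level one newforms by congruences modulo many auxiliary primes; see also \cite{DP}. Newton and Thorne \cite{NT} pass to $p=2$, where they can use the explicit description of Buzzard and Kilford \cite{BK}. Here $p$ is arbitrary and fixed, and there is no base case. For fixed $p$, the closest earlier result is Hida's theorem \cite{Hi} that Hecke fields have unbounded degree over $\Q(\mu_{p^\infty})$ along a non-CM ordinary family. In another direction, the ghost conjecture gives finiteness of the number of families with a given residual representation, under local hypotheses \cite{LTXZ}.

The proof has three steps. Let $S$ be a class of linked families. First, the traces of Hecke operators on the classical points of $S$ are moments of a $p$-adic measure, and they are also Galois equivariant algebraic integers of controlled size. An auxiliary polynomial argument, in the tradition of the Borel--Dwork theorem \cite{Dw}, shows that the measure is supported on finitely many rational integers. So $S$ satisfies a trace formula with the same frequencies as the Eichler--Selberg formula. Second, these frequencies are well spaced, and this improves the large sieve inequality for $S$. By the Rankin--Selberg functional equation, the improvement forces $S$ or its complement to have density zero in each type, along a sequence of weights. Third, the halo theorem shows that a nonempty $S$ has positive density.

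Let us state the limits of the result. We do not prove Maeda's conjecture in any weight, nor that the eigencurve has finitely many components. We do not know whether the steps (2) in Definition \ref{def:link} can be omitted. We treat only $\mathrm{GL}_2$ over $\Q$, and not the families of higher rank in \cite{Liu}. The halo theorem for $\mathrm{GL}_2$ is quoted from the preprint \cite{DY}; it is not used before \S5.

\section*{Notations}

We regard $\Qbar$ as a subfield of $\C$ and fix an embedding $\Qbar\to\C_p$. Let $\W$ be the space of continuous characters $\kappa$ of $\Z_p^\times$. It is a union of $p-1$ open discs with coordinate $T=\kappa(1+p)-1$. To the weight $(k,\psi)$ we attach the character $\kappa_{k,\psi}(z)=z^{k-1}\psi(z)$. The curve $\CC$ is built from $U_p$, the operators $T_n$ with $(n,Np)=1$, and the diamond operators $\langle d\rangle$ with $d\in(\Z/N)^\times$. We write $h(x)$ for the eigenvalue of an operator $h$ at $x\in\CC$, and $m(x)$ for the dimension of the corresponding generalized eigenspace of overconvergent forms. The letter $q$ denotes a prime, and $\sigma_0(n)$ is the number of divisors of $n$. For $P\in\Z[t]$, let $\|P\|$ be the sum of the absolute values of its coefficients.

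\section{Finite slope families of modular forms}

We refer to \cite{CM} and \cite{Bu} for the eigencurve. We will use that Hecke eigenvalues on $\CC$ are $p$-adically integral, that $\CC$ carries a pseudorepresentation of $G_\Q$, and that the image of a family in $\W$ is the complement of a discrete subset of one disc. We also need the following two theorems.

\begin{theorem}[Coleman \cite{C1}, \cite{C2}]\label{thm:coleman}
Let $k\geq2$, and let $\psi\neq1$ have conductor $p^r$. The map $\theta^{k-1}$ from overconvergent forms of weight $(2-k,\psi)$ to those of weight $(k,\psi)$ is injective. Up to semisimplification, the finite slope part of its cokernel is the sum of $S_k(\Gamma_1(N)\cap\Gamma_0(p^r),\psi)$ and the space of ordinary Eisenstein series. In particular, a point of weight $(k,\psi)$ whose slope lies strictly between $0$ and $k-1$ is a classical cusp form.
\end{theorem}

\begin{theorem}[Diao--Yao \cite{DY}, after Liu--Wan--Xiao \cite{LWX}]\label{thm:halo}
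There is a $\rho<1$ such that the part of $\CC$ over $|T|>\rho$ is a disjoint union of curves, each finite and flat over the annulus $\rho<|T|<1$ in one disc of $\W$. On each of these curves the slope is a constant multiple of $v_p(T)$.
\end{theorem}

From now on, $r_0$ is so large that all admissible weights satisfy $|T|>\rho$.

\begin{defn}
A set $S$ of families is \emph{saturated} if it is a union of classes of linked families. Its complement $S^c$ is then saturated as well. We write $x\in S$ if the point $x$ lies on a family in $S$.
\end{defn}

For the rest of this section and the next, fix a saturated set $S$ and an operator $h=\langle d\rangle T_nU_p$ with $(n,Np)=1$. Put $D=pn$. For admissible $(k,\psi)$, let
\[
\tau(k,\psi)=\sum_{x\in S}m^{\mathrm{cl}}(x)h(x),
\]
where $x$ runs over the classical points of weight $(k,\psi)$, and $m^{\mathrm{cl}}(x)$ is the multiplicity of $x$ in the cokernel in Theorem \ref{thm:coleman}. This is an algebraic integer. Since $S$ is saturated,
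\begin{equation}\label{eq:equiv}
\sigma(\tau(k,\psi))=\tau(k,\sigma\circ\psi)\qquad\text{for all }\sigma\in\mathrm{Gal}(\Qbar/\Q).
\end{equation}

\begin{prop}\label{prop:measure}
There is an $\mathcal{O}_{\C_p}$-valued measure $\mu$ on $\Z_p^\times$ such that, for all admissible $(k,\psi)$,
\[
\tau(k,\psi)=\int\psi(z)\bigl(z^{k-1}-(D/z)^{k-1}\bigr)\,d\mu(z).
\]
\end{prop}
\begin{proof}
For a family $E$, let $m(E)$ be the generic value of $m(x)$ on $E$, and let $e_E(x)$ be the local degree of $E\to\W$ at $x$. Put $m_S(x)=\sum_{E\in S}m(E)e_E(x)$, so that $m=m_S+m_{S^c}$.

Let $\alpha$ be $1$ or $1+p\langle d\rangle T_n$. By the construction of the eigencurve, $\CC$ is finite over the Fredholm hypersurface of $\alpha U_p$, and the divisor of $\det(1-X\alpha U_p)$ is the push-forward of $\sum_Em(E)[E]$. The push-forward of $\sum_{E\in S}m(E)[E]$ is therefore also the divisor of a Fredholm series (\cite[\S1.3]{CM}, \cite[\S4]{Con}). At the weight $\kappa$, this series is $\prod_x(1-X(\alpha U_p)(x))^{m_S(x)}$, where $x$ runs over the points of weight $\kappa$. Subtracting the coefficients of $X$ for the two choices of $\alpha$, we see that
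\[
I(\kappa)=\sum_xm_S(x)h(x)
\]
is analytic on $\W$. It is bounded by $1$, so $I(\kappa)=\int\kappa\,d\mu$ for an $\mathcal{O}_{\C_p}$-valued measure $\mu$.

Now let $(k,\psi)$ be admissible. All families through a classical point are adjacent, by Definition \ref{def:link}(1) with $\sigma=1$. If $x'$ has weight $(2-k,\psi)$, then all families through $x'$ or $\theta^{k-1}x'$ are linked. By Theorem \ref{thm:coleman}, this accounts for all points of weight $(k,\psi)$ or $(2-k,\psi)$. Hence none of these points lies on both $S$ and $S^c$, and $x'\in S$ if and only if $\theta^{k-1}x'\in S$. Since $h(\theta^{k-1}x')=D^{k-1}h(x')$, Theorem \ref{thm:coleman} gives
\[
\tau(k,\psi)=I(\kappa_{k,\psi})-D^{k-1}I(\kappa_{2-k,\psi}).\qedhere
\]
\end{proof}

\section{The trace formula of a saturated set}

We begin with a rationality criterion for $p$-adic measures. Call $(B,B')$ a \emph{test pair of depth $r$} if $B$ and $B'$ are distinct residue classes modulo $p^r$ in $\Z_p^\times$ which agree modulo $p^{r_0}$.

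\begin{lemma}\label{lem:rigid}
Let $\nu$ be an $\mathcal{O}_{\C_p}$-valued measure on $\Z_p^\times$, and let $C\geq1$. Suppose that for every test pair $(B,B')$ of every depth $r$, and every $P\in\Z[t]$, the number
\[
(p-1)p^r\int(1_B-1_{B'})P\,d\nu
\]
is a rational integer of absolute value at most $p^{3r}C^{1+\deg P}\|P\|$. Then $\nu$ is a finite sum $\sum c_t\delta_t$ with $t\in\Z$ and $c_t\in\Q$.
\end{lemma}
\begin{proof}
Take $r>r_0$ with $8C^{14}\leq p^{r/4}$, and let $(B,B')$ be a test pair of depth $r$. There are more than $p^{2r}$ polynomials of degree at most $7$ with integer coefficients in $[0,p^{r/4}]$. Two of them agree modulo $p^r$ on $B\cup B'$. Their difference $Q$ is nonzero, has $\|Q\|\leq8p^{r/4}$, and is divisible by $p^r$ on $B\cup B'$. It is not constant, as its coefficients are smaller than $p^r$.

Let $P=t^iQ^j$ with $0\leq i<\deg Q$ and $j\geq7$. The integer in the hypothesis is divisible by $p^{rj}$, while its absolute value is at most
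\[
p^{3r}(8C^{14}p^{r/4})^j\leq p^{3r+rj/2}<p^{rj}.
\]
So it vanishes. These polynomials $P$ span the ideal $Q^7\Q[t]$. As polynomials are dense in the continuous functions, the measure $Q^7(1_B-1_{B'})\nu$ is zero. Thus $\nu|_B$ is supported on the zeros of $Q$. Every class $B$ modulo $p^r$ belongs to a test pair, so $\nu$ is a finite sum $\sum c_t\delta_t$ with $t\in\Z_p^\times$ and $c_t\neq0$.

Given $t$ in the support, choose a test pair of some large depth $r'$ such that $t\in B$ and $B\cup B'$ contains no other point of the support. Then $(p-1)p^{r'}c_tt^j\in\Z$ for all $j\geq0$. Hence $c_t\in\Q$ and $t\in\Z$.
\end{proof}

For an integer $t$ prime to $p$, let $\gamma_t$ be the root of $X^2-tX+D$ which is a $p$-adic unit, and let $\gamma'_t=D/\gamma_t$ be the other root.

\begin{theorem}\label{thm:trace}
There are rational numbers $c_t$, indexed by the integers $t$ prime to $p$ and almost all zero, such that for all admissible $(k,\psi)$,
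\[
\tau(k,\psi)=\sum_tc_t\,\psi(\gamma_t)\,\frac{\gamma_t^{k-1}-\gamma_t'^{\,k-1}}{\gamma_t-\gamma'_t}.
\]
\end{theorem}
\begin{proof}
The map $z\mapsto t=z+D/z$ is an isometry of $\Z_p^\times$ onto itself. Let $\nu$ be the push-forward of $(z-D/z)\mu$. Define $P_j\in\Z[t]$ by $P_{-1}=0$, $P_0=1$ and $tP_j=P_{j+1}+DP_{j-1}$. Then $(z-D/z)P_j(t)=z^{j+1}-(D/z)^{j+1}$.

Let $(B,B')$ be a test pair of depth $r$, and choose points $b$ and $b'$ which map into $B$ and $B'$. By Proposition \ref{prop:measure} and Fourier inversion on $(\Z/p^r)^\times$,
\[
(p-1)p^r\int(1_B-1_{B'})P_j\,d\nu=p\sum_{\psi\bmod p^r}\bigl(\psi(b)^{-1}-\psi(b')^{-1}\bigr)\tau(j+2,\psi).
\]
Only characters of conductor greater than $p^{r_0}$ contribute, since $b\equiv b'\pmod{p^{r_0}}$. By (\ref{eq:equiv}), the right hand side is a rational integer.

The number $\tau(j+2,\psi)$ is a sum of $O_N((j+1)p^r)$ eigenvalues of $h$, each of complex absolute value at most $\sigma_0(n)D^{j+1}$. So the right hand side is at most $p^{2r}C_1^{j+1}$ in absolute value, with $C_1$ independent of $r$ and $j$. By the recurrence, $t^j$ is an integral combination of $P_0,\dots,P_j$, and the absolute values of the coefficients sum to at most $(1+D)^j$. Thus Lemma \ref{lem:rigid} applies to $\nu$, and the theorem follows from Proposition \ref{prop:measure}.
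\end{proof}

We now pass to the complex numbers. Until the end of \S4, fix a character $\psi$ of conductor $p^r>p^{r_0}$ and a character $\chi$ modulo $N$, and put $\omega=\chi\psi$. Implied constants may depend on $N$, $p$ and $\omega$.

Let $\F_k$ be the set of normalized newforms of weight $k$, nebentypus $\omega$ and level dividing $Np^r$. Write $\lambda_f(n)n^{(k-1)/2}$ for the Fourier coefficients of $f\in\F_k$. Then $|\lambda_f(n)|\leq\sigma_0(n)$ by Deligne's theorem, and $u_f=\lambda_f(p)$ has absolute value $1$. If $f$ has level $N'p^r$, it defines a classical point of multiplicity $m_f=\sigma_0(N/N')$. Let $\F_k(S)$ be the set of $f\in\F_k$ lying on $S$, and put
\[
a_n(k)=\sum_{f\in\F_k(S)}m_fu_f\lambda_f(n)\qquad\text{for }(n,Np)=1.
\]
We set $a_n(k)=0$ for all other $n$.

\begin{cor}\label{cor:trace}
Let $(n,Np)=1$. For $t^2<4pn$, define $\vartheta_t\in(0,\pi)$ by $t=2\sqrt{pn}\cos\vartheta_t$. There are complex numbers $b_{n,t}$ such that, uniformly in $n$ and $k\geq2$,
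\[
a_n(k)=\sum_{t\in\Z,\ t^2<4pn}b_{n,t}\sin((k-1)\vartheta_t)+O(\sigma_0(n)).
\]
\end{cor}
\begin{proof}
An ordinary Eisenstein series has $T_n$-eigenvalue $\sum_{e\mid n}\chi_1(n/e)\chi_2(e)\psi(e)e^{k-1}$ and $U_p$-eigenvalue $\chi_1(p)$, for characters $\chi_1,\chi_2$ modulo $N$. It lies on $S$ if and only if its Eisenstein family is in $S$, and this depends on $k$ only modulo $p-1$. We take the linear combination of Theorem \ref{thm:trace} over $d$ which isolates $\chi$, and subtract the Eisenstein series. This gives
\[
D^{(k-1)/2}a_n(k)=\sum_t\beta_t(\gamma_t^{k-1}-\gamma_t'^{\,k-1})-\sum_{\zeta^{p-1}=1}\sum_{e\mid n}\beta_{\zeta,e}(\zeta e)^{k-1},
\]
with coefficients independent of $k$, and with $\beta_{\zeta,e}=O(1)$.

The left hand side is $O_n(kD^{k/2})$. Hence the total coefficient of each exponential with base of absolute value greater than $\sqrt D$ is zero. Distinct $t$ give disjoint pairs of roots, and $t^2\neq4D$ since $p\nmid t$. If $t^2>4D$, one root has absolute value greater than $\sqrt D$. So $\beta_t=0$ unless this root is some $\zeta e$, and in that case $\beta_t=\pm\beta_{\zeta,e}$.

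Apart from the terms with $t^2<4D$, there remain $O(\sigma_0(n))$ exponentials. They have bounded coefficients, and bases of absolute value at most $\sqrt D$. This proves the corollary.
\end{proof}

\section{Mean square estimates}

The first two lemmas are of a standard kind. We include proofs because we cannot afford to lose a power of $\log k$. For $f\in\F_k$, let $R(f)$ be the residue of $\sum|\lambda_f(n)|^2n^{-s}$ at $s=1$.

\begin{lemma}\label{lem:residue}
We have $\sum_{f\in\F_k}R(f)\ll k$.
\end{lemma}
\begin{proof}
We may assume that $k$ is large. The convexity bound for the Rankin--Selberg $L$-function on $\RE s=3/4$ gives
\[
\sum_n|\lambda_f(n)|^2e^{-n/X}=R(f)X+O(kX^{3/4}).
\]
Multiply by $X^{-2}$ and integrate over $k^4\leq X\leq k^5$. Since $e^{-n/k^5}\ll n^{-1/\log k}$, we obtain for any fixed $\eta>0$ that
\[
R(f)\log k\ll\sum_n\frac{|\lambda_f(n)|^2}{n^{1+1/\log k}}\ll_\eta\prod_{q\leq k^\eta,\ q\nmid Np}\Bigl(1+\frac{|\lambda_f(q)|^2}{q}\Bigr).
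\]
The second step uses Deligne's bound and Mertens' estimates.

Expand the product as a sum of $|\lambda_f(n)|^2/n$ over squarefree $n$. With these weights, the mean of $\log n$ is at most $4\sum_{q\leq k^\eta}q^{-1}\log q\leq5\eta\log k$. So the terms with $n\leq k^{10\eta}$ contribute at least half of the sum.

For squarefree $n$ prime to $Np$, we have $|\lambda_f(n)|^2=\sum_{e\mid n}\overline{\omega}(e)\lambda_f(e^2)$. By the Eichler--Selberg formula, the normalized trace of $T_{e^2}$ on $S_k(Np^r,\omega)$ is $O(k/e+e^A)$ for an absolute constant $A$; see \cite{Se}. By positivity,
\[
\log k\sum_{f\in\F_k}R(f)\ll_\eta\sum_{n\leq k^{10\eta}}\frac1n\sum_{e\mid n}\Bigl(\frac ke+e^A\Bigr).
\]
For small $\eta$ this is $O(k\log k)$.
\end{proof}

\begin{lemma}\label{lem:sieve}
For $M\geq1$ we have $\sum_{n\leq M}|a_n(k)|^2\ll(M+k)k$.
\end{lemma}
\begin{proof}
Let $G=\sum_{f\in\F_k(S)}m_fu_ff$. Distinct newforms are orthogonal. By Rankin's formula, the Petersson norm $\langle f,f\rangle$ on $\Gamma_0(Np^r)$ is a constant multiple of $(4\pi)^{-k}\Gamma(k)R(f)$. So $\langle G,G\rangle\ll k(4\pi)^{-k}\Gamma(k)$ by Lemma \ref{lem:residue}.

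The region $0\leq x\leq1$, $y\geq Y$ of the upper half plane meets each orbit of $\Gamma_0(Np^r)$ in $O(1+1/Y)$ points; compare \cite[\S5.1]{Iw}. Parseval's identity then gives
\[
\sum_n|a_n(k)|^2(4\pi)^{1-k}\int_{4\pi nY}^\infty e^{-y}y^{k-2}\,dy\ll(1+1/Y)\langle G,G\rangle.
\]
Take $Y=(k-1)/(8\pi M)$. For $n\leq M$ the integral is $\gg\Gamma(k-1)$, and the lemma follows.
\end{proof}

Lemma \ref{lem:sieve} holds for an arbitrary subset of $\F_k$. The trace formula improves it when $M$ is smaller than $k^2$.

\begin{prop}\label{prop:mean}
For integers $K\geq1$ we have
\[
\frac1K\sum_{K<k\leq2K}\ \sum_{n\geq1}\frac{|a_n(k)|^2}{n^{5/4}}\ll K^{1/2}.
\]
\end{prop}
\begin{proof}
Let $V(K,M)=K^{-1}\sum_{K<k\leq2K}\sum_{n\leq M}|a_n(k)|^2$. We recall an inequality of Montgomery and Vaughan \cite{MV}. If the real numbers $\alpha_j$ are $\delta$-spaced modulo $1$, then
\[
(K-\delta^{-1})\sum_j|b_j|^2\leq\sum_{K<k\leq2K}\Bigl|\sum_jb_je^{2\pi ik\alpha_j}\Bigr|^2\leq(K+\delta^{-1})\sum_j|b_j|^2.
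\]

The numbers $t$ in Corollary \ref{cor:trace} are integers, and $\sin\vartheta_t\geq1/(2\sqrt{pn})$. Hence the angles $\pm\vartheta_t$ are $1/(2\sqrt{pn})$-spaced modulo $2\pi$. Put $K_1=\lceil8\pi\sqrt{pM}\rceil$. For $n\leq M$ and $K\geq K_1$, the mean square of the trigonometric sum in Corollary \ref{cor:trace} over $K<k\leq2K$ is thus at most three times its mean square over $K_1<k\leq2K_1$. By Lemma \ref{lem:sieve}, we get
\[
V(K,M)\ll V(K_1,M)+\sum_{n\leq M}\sigma_0(n)^2\ll M^{3/2}\qquad(K\geq K_1).
\]
For $K<K_1$, the same lemma gives $V(K,M)\ll MK$. So $V(K,M)\ll M\min(M^{1/2},K)$ in all cases. We conclude by summing $M^{-5/4}V(K,M)$ over the powers $M$ of $2$.
\end{proof}

\section{A zero-one law}

Let $X_q$ be the space of irreducible tempered representations of $\mathrm{GL}_2(\Q_q)$ with central character $\omega_q$ and conductor dividing $Np^r$. Its connected components are types. They are finite in number and of three kinds, and we put a probability measure $\nu_q$ on each.
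\begin{itemize}
\item A square-integrable representation is an isolated point.
\item A type of principal series whose two characters have ramified ratio is a circle. We parametrize it by twisting these characters by the unramified characters with values $e^{\pm i\vartheta}$ at $q$, and we use the measure $d\vartheta/2\pi$.
\item The twists of the unramified principal series by a fixed character form an interval $0\leq\vartheta\leq\pi$. Here we use the measure $\frac2\pi\sin^2\vartheta\,d\vartheta$.
\end{itemize}
Put $Y=\prod_{q\mid Np}X_q$, $Z=\prod_{q\nmid Np}X_q$ and $X=Y\times Z$, and let $\nu$ be the product measure. The space $X_p$ is a single circle, on which $u_f$ is a continuous function $u$. So a connected component $\ty$ of $Y$ amounts to a choice of type at each $q\mid N$. We call $\ty$ a type as well.

Each $f\in\F_k$ defines a point $x(f)\in X$. We use the following equidistribution theorem, a standard consequence of the trace formula (see \cite{Se}, \cite{Sh}). As $k\to\infty$ with $(-1)^k=\omega(-1)$, the measures $k^{-1}\sum_{f\in\F_k}\delta_{x(f)}$ converge weakly to a positive multiple of the product of the local Plancherel measures.

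Each local Plancherel measure has a continuous positive density with respect to $\nu_q$. For $q\nmid Np$ this density is $\sum_{j\geq0}q^{-j}\mathsf{U}_{2j}(\vartheta)$, where the functions $\mathsf{U}_j(\vartheta)=\sin((j+1)\vartheta)/\sin\vartheta$ are orthonormal. The product of these densities converges in $L^2$, and it is positive almost everywhere by Kakutani's theorem. As $m_f$ depends only on the type of $f$, we have
\[
\frac1k\sum_{f\in\F_k}m_f\delta_{x(f)}\longrightarrow\Phi\nu,
\]
where $\Phi\in L^2(X,\nu)$ is positive almost everywhere. On each set $\ty\times Z$, it is a constant times the product of the local densities.

Next we recall the Rankin--Selberg $L$-function \cite{Ja}. For $x,y\in X$, let $L_q(s;x,y)$ be the local factor of $x_q\times y_q^\vee$. Let $L(s;x,y)$ be the product of these factors over all primes, which converges for $\RE s>1$. If $f\neq g$ lie in $\F_k$, then
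\[
\Lambda(s;f,g)=c(f,g)^{s/2}\,\Gamma(s)\Gamma(s+k-1)L(s;f,g)
\]
is entire of finite order, and $\Lambda(1-s;f,g)=\varepsilon(f,g)\Lambda(s;f,g)$. Here $c$ is the conductor divided by $(2\pi)^4$. We have used that $x_q\times y_q^\vee$ is self-dual with trivial determinant, because the central characters agree.

The local root numbers are continuous and have square $1$. So $\varepsilon$, like $c$, is a locally constant function on $Y\times Y$. The root number of $\pi\times\pi^\vee$ is the value at $-1$ of the central character of $\pi$, by \cite{BH} at the finite places and by direct computation at infinity. Hence $\varepsilon=1$ on the diagonal.

\begin{lemma}\label{lem:kernel}
For $0<s<1$, the kernel $K_q(s;x,y)=(1-q^{-2s})L_q(s;x,y)$ on $X_q\times X_q$ is positive and symmetric. As $s\to0^+$, the following are true.
\begin{enumerate}
\item[(1)] Its integral in either variable is bounded.
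\item[(2)] It is $O(s)$ outside any fixed neighborhood of the diagonal.
\item[(3)] On the $L^2$ space of each component, the operator with this kernel tends strongly to a positive multiple of the identity.
\item[(4)] On a circle or an interval, $K_q(s;\vartheta,\vartheta')\gg_q s/(s^2+|\vartheta-\vartheta'|^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inverse roots of $L_q^{-1}$, as a polynomial in $q^{-s}$, have absolute value at most $1$ and are stable under complex conjugation. This gives positivity, and self-duality gives symmetry. The factor $L_q$ has a pole at $s=0$ only if the two local parameters have an indecomposable summand in common. As their determinants agree, this happens only on the diagonal. Compactness now gives (2).

At an isolated point of the diagonal the pole is simple, so $K_q$ has a positive limit. On a circle, $K_q$ is the Poisson kernel $\sum_{j\in\Z}q^{-|j|s}e^{ij(\vartheta-\vartheta')}$. On an interval,
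\[
K_q=\frac{1-q^{-2s}}{|1-q^{-s}e^{i(\vartheta-\vartheta')}|^2\,|1-q^{-s}e^{i(\vartheta+\vartheta')}|^2}=\sum_{j\geq0}q^{-js}\mathsf{U}_j(\vartheta)\mathsf{U}_j(\vartheta').
\]
The remaining assertions follow from these formulas.
\end{proof}

The space $L^2(Z)$ has the orthonormal basis $\prod_q\mathsf{U}_{v_q(n)}(\vartheta_q)$, indexed by the positive integers $n$ prime to $Np$. For $\RE s>0$, let $\mathsf{P}_s$ be the operator which multiplies the $n$-th basis vector by $n^{-s}$. It is the tensor product of the operators with kernels $K_q$ for $q\nmid Np$. For real $s$ it is a contraction which preserves positivity, and it tends strongly to the identity as $s\to0^+$.

For functions $\Phi_1,\Phi_2\geq0$ on $X$ with $\Phi_1+\Phi_2=\Phi$, and for $x,y\in Y$, we put
\[
J(s;x,y)=\bigl\langle\mathsf{P}_s\Phi_1(x,\cdot),\Phi_2(y,\cdot)\bigr\rangle\prod_{q\mid Np}K_q(s;x,y).
\]
The inner product is uniformly bounded, and $J\geq0$ for real $s$.

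\begin{lemma}\label{lem:zero-one}
Suppose that $\iint_{Y\times Y}J(s;x,y)=O(s)$ as $s\to0^+$. Then for each type $\ty$, one of $\Phi_1$ and $\Phi_2$ vanishes almost everywhere on $\ty\times Z$.
\end{lemma}
\begin{proof}
Since $J\geq0$, we may restrict the integral to $\ty\times\ty$. Letting $s\to0$ and using Lemma \ref{lem:kernel}(3), we get $\Phi_1\Phi_2=0$. So $\Phi_1=1_A\Phi$ on $\ty\times Z$, for a measurable set $A$.

Consider one coordinate $\vartheta$ of $\ty\times Z$ which ranges over a circle or an interval, and write $z$ for the other coordinates. Fix $\delta>0$. For $s\leq\delta$, Lemma \ref{lem:kernel}(4) bounds the kernel in this coordinate from below by a constant times $s/(\delta^2+|\vartheta-\vartheta'|^2)$. We divide by $s$, let $s\to0$ in the other coordinates, and then let $\delta\to0$. This yields
\[
\iiint\frac{\Phi_1(\vartheta,z)\Phi_2(\vartheta',z)}{|\vartheta-\vartheta'|^2}\,d\nu_q(\vartheta)\,d\nu_q(\vartheta')\,d\nu(z)<\infty.
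\]

Let $I$ be a compact interval in the interior of the range of $\vartheta$, and put
\[
\phi_z(h)=\int_{I\cap(I-h)}|1_A(\vartheta+h,z)-1_A(\vartheta,z)|\,d\vartheta.
\]
Then $\int_0^1\phi_z(h)h^{-2}\,dh<\infty$ for almost all $z$. This forces $1_A(\cdot,z)$ to be almost everywhere constant on $I$, by the following familiar argument (compare \cite{Br}). Otherwise the continuous function $\phi_z$ has a positive lower bound on some interval. Since $\phi_z(jh)\leq j\phi_z(h)$ for positive integers $j$, we get $\phi_z(h)\gg h$ for small $h$, and the integral diverges.

Thus $1_A$ is almost everywhere independent of each coordinate. By Kolmogorov's zero-one law, it is almost everywhere constant.
\end{proof}

\begin{theorem}\label{thm:zero-one}
Let $S$ be saturated, let $\ty$ be a type, and let $\mathcal{K}$ be an infinite arithmetic progression of weights. Then $\F_k(S)$ and $\F_k(S^c)$ cannot both contain $\gg k$ forms of type $\ty$ for all large $k\in\mathcal{K}$.
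\end{theorem}
\begin{proof}
Suppose that they do. Define $a'_n(k)$ in the same way as $a_n(k)$, with $S^c$ in place of $S$. By Proposition \ref{prop:mean} for $S$ and $S^c$, there is an infinite sequence of $k\in\mathcal{K}$ along which
\begin{equation}\label{eq:good}
\sum_n\bigl(|a_n(k)|^2+|a'_n(k)|^2\bigr)n^{-5/4}\ll k^{1/2}.
\end{equation}
After passing to a subsequence, the measures $k^{-1}\sum m_f\delta_{x(f)}$ over $\F_k(S)$ and over $\F_k(S^c)$ converge weakly. Their limits are $\Phi_1\nu$ and $\Phi_2\nu$, with $\Phi_i\geq0$ and $\Phi_1+\Phi_2=\Phi$. Both give positive mass to the open and closed set $\ty\times Z$. We will contradict Lemma \ref{lem:zero-one}.

For $x,y\in Y$, put
\[
w(s;x,y)=\varepsilon(x,y)\,c(x,y)^{s-1/2}\,u(x)\overline{u(y)}\prod_{q\mid Np}L_q(1-s;x,y)^{-1},
\]
and consider
\[
H_k(s)=\frac{\Gamma(s)}{k^2}\sum_{f\in\F_k(S)}\ \sum_{g\in\F_k(S^c)}m_fm_g\,w(s;f,g)L(s;f,g).
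\]
The two sets of forms are disjoint, so $H_k$ is entire of finite order. On the line $\RE s=2$ it is bounded uniformly in $k$, because $|\F_k|\ll k$.

Let $\zeta^{Np}$ be the zeta function without its Euler factors at $Np$. For $\RE s>1$, the part of $L(s;f,g)$ prime to $Np$ equals $\zeta^{Np}(2s)\sum_{(n,Np)=1}\lambda_f(n)\overline{\lambda_g(n)}n^{-s}$. So for $\RE s<0$, the functional equation gives
\[
H_k(s)=\frac{\Gamma(1-s)\Gamma(k-s)}{k^2\,\Gamma(k-1+s)}\,\zeta^{Np}(2-2s)\sum_n\frac{a_n(k)\overline{a'_n(k)}}{n^{1-s}}.
\]
On the line $\RE s=-1/4$, Stirling's formula and (\ref{eq:good}) show that
\[
H_k(s)\ll|\Gamma(1-s)|\,k^{-2}(k+|s|)^{3/2}k^{1/2}\ll1.
\]
By the Phragm\'en--Lindel\"of principle, the functions $H_k$ are uniformly bounded on the strip $-1/4\leq\RE s\leq2$. By Montel's theorem, a subsequence converges to a holomorphic function $H$ on the open strip.

For $\RE s>1$, the function $wL$ is continuous on $X\times X$. Weak convergence therefore gives
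\[
H(s)=\Gamma(s)\zeta(2s)\,\Psi(s),\qquad\text{where}\quad\Psi(s)=\iint_{Y\times Y}w(s;x,y)J(s;x,y).
\]
The function $\Psi$ is holomorphic for $\RE s>0$, so this identity persists for $0<\RE s<2$. Now $H$ is holomorphic at $0$, whereas $\Gamma(s)\zeta(2s)$ has a pole there. Hence $\Psi(s)=O(s)$ as $s\to0^+$.

On the diagonal of $Y\times Y$, the number $w(0;x,x)$ is real and positive. So $\RE w$ has a positive lower bound on some neighborhood of the diagonal, for all small $s\geq0$. Outside this neighborhood the integral of $J$ is $O(s)$, by Lemma \ref{lem:kernel}(1) and (2). Taking the real part of $\Psi$, we conclude that $\iint J=O(s)$. This contradicts Lemma \ref{lem:zero-one}.
\end{proof}

\section{Families near the boundary of weight space}

In this section, $S$ is saturated, and $f\in S$ is a cuspidal classical point of admissible weight $(k_0,\psi)$. We use Theorem \ref{thm:halo} to produce many more such points.

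\begin{lemma}\label{lem:move}
Suppose that $f$ has slope $\alpha>0$. Let $k\equiv k_0\pmod{2(p-1)}$ with $k-1>\alpha$. Then $S$ contains a cusp form of weight $(k,\psi)$ with the same slope, nebentypus and type as $f$.
\end{lemma}
\begin{proof}
The weights $(k_0+2(p-1)s,\psi)$ with $|s|\leq1$ form a closed disc $\Delta\subset\W$, on which $|T|$ is constant. Choose a family through $f$, and an irreducible component $\mathcal{Z}$ through $f$ of its part over $\Delta$. By Theorem \ref{thm:halo}, $\mathcal{Z}$ is finite and surjective over $\Delta$, and has constant slope $\alpha$. By Theorem \ref{thm:coleman}, its points of weight $(k,\psi)$ with $k-1>\alpha$ are cusp forms. The tame character is constant on $\mathcal{Z}$.

It remains to show that all classical cusp forms on $\mathcal{Z}$ have the same type at a prime $q\mid N$. We use local-global compatibility, and Grothendieck's monodromy theorem in families \cite[\S7.8]{BC}. The traces of the inertia group at $q$ are constant on $\mathcal{Z}$. They determine whether a cusp form is supercuspidal at $q$, and they determine the type of a principal series.

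If one cusp form on $\mathcal{Z}$ is a twist of the Steinberg representation at $q$, then the monodromy operator is nonzero at the generic point. So the two eigenvalues of a Frobenius element have ratio $q^{\pm1}$ everywhere on $\mathcal{Z}$. By temperedness, all cusp forms on $\mathcal{Z}$ are then twists of the Steinberg representation.

Finally, suppose that the cusp forms on $\mathcal{Z}$ are square-integrable at $q$. Their unitary local components have the same central character and are unramified twists of one another. So there are at most two possibilities, and these are distinguished by the traces of the Weil group. The unitarily normalized traces are analytic on $\mathcal{Z}$, because $q^{(k-k_0)/2}=q^{(p-1)s}$ is analytic on $\Delta$. Each takes at most two values on a Zariski dense set, and is therefore constant.
\end{proof}

The next argument alternates deformation with the reflection of slopes, as in \cite{LWX} and \cite{NT}.

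\begin{prop}\label{prop:density}
For all large $k\equiv k_0\pmod{2(p-1)}$, the set $S$ contains $\gg k$ cusp forms of weight $(k,\psi)$ with the same nebentypus and type as $f$.
\end{prop}
\begin{proof}
Complex conjugation preserves $S$. It takes a cusp form of weight $(k,\psi)$ and slope $\alpha$ to one of weight $(k,\psi^{-1})$ and slope $k-1-\alpha$, because the $U_p$-eigenvalue $a$ satisfies $a\overline a=p^{k-1}$. It also conjugates the nebentypus and the type. So it suffices to treat either $f$ or its conjugate, and we may assume that $f$ has slope $\alpha>0$.

Fix $k_1\equiv k_0\pmod{2(p-1)}$ with $k_1-1>\alpha$. For $j\geq0$, put $k_2=k_1+2(p-1)j$. Using Lemma \ref{lem:move}, we move $f$ to weight $k_1$, conjugate, move to weight $k_2$, and conjugate again. We obtain a cusp form on $S$ with the nebentypus and type of $f$, and with slope
\[
k_2-1-(k_1-1-\alpha)=\alpha+2(p-1)j.
\]
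By Lemma \ref{lem:move} again, there is such a form in weight $k$ whenever $\alpha+2(p-1)j<k-1$. Different values of $j$ give different forms.
\end{proof}

\section{Proof of the main theorem}

Fix a character $\psi_0$ of $\Z_p^\times$ of $p$-power order and of conductor greater than $p^{r_0}$. For $a\in\Z/(p-1)$, let $\W_a$ be the disc of characters which restrict to $z\mapsto z^a$ on $\mu_{p-1}$. For each integer $k$ there is a unique twist $\psi_{a,k}$ of $\psi_0$ by a character modulo $p$ such that the weight $(k,\psi_{a,k})$ lies in $\W_a$. All these weights lie on the circle $|T|=|\psi_0(1+p)-1|$.

We say that a saturated set $S$ \emph{covers} $a$ if it contains a point of positive slope over this circle in $\W_a$.

\begin{lemma}\label{lem:cover}
Every nonempty saturated set covers some $a$. If $S$ covers $a$, then there is an $\alpha>0$ such that $S$ contains a cusp form of weight $(k,\psi_{a,k})$ and slope $\alpha$ for every large $k$.
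\end{lemma}
\begin{proof}
Let $E\in S$ lie over $\W_b$. The weights $(2-k,\psi_{b,2-k})$ with $k\geq2$ form an infinite subset of an affinoid. So $E$ has a point $x'$ over one of them. The point $\theta^{k-1}x'$ lies on $S$, has positive slope, and lies over the circle in some disc. This proves the first assertion.

By Theorem \ref{thm:halo}, a family with a point of slope $\alpha$ over the circle in $\W_a$ has a point of slope $\alpha$ over every weight on this circle. The second assertion now follows from Theorem \ref{thm:coleman}.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}

We begin with (2). Let $S$ be the class of linked families which contains the families through $f$. If the assertion fails, then $g\in S^c$. By Proposition \ref{prop:density}, both $\F_l(S)$ and $\F_l(S^c)$ contain $\gg l$ forms of the common type of $f$ and $g$, for all large $l\equiv k\pmod{2(p-1)}$. This contradicts Theorem \ref{thm:zero-one}.

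For (3), Lemma \ref{lem:cover} shows that each class contains a cusp form of some weight $(k,\psi_{a,k})$. There are only finitely many possibilities for its nebentypus, for its type, and for $k$ modulo $2(p-1)$. By (2), these data determine the class.

For (1), let $N=1$. Then $\CC$ lies over the discs $\W_a$ with $a$ odd. Let $S$ be a class, and suppose that it covers $a$. For every large $k$, it contains a cusp form of weight $(k,\psi_{a,k})$ and of fixed slope $\alpha$. The complex conjugate of this form has slope $k-1-\alpha>0$, and it lies over the circle in $\W_{2(k-1)-a}$. Varying $k$, we see that $S$ covers every odd residue modulo $p-1$. By Lemma \ref{lem:cover}, any two classes therefore contain cusp forms of a common admissible weight. By (2), they coincide. \qed

\end{document}
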